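# Two-colorings of the plane that avoid a triangle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the Lebesgue measurable two-colorings of the plane that avoid a given triangle. The triangle must be equilateral, and the coloring must be one of the zebra-like colorings of Jelínek, Kynčl, Stolař and Valla, who obtained this characterization for polygonal colorings. We also show that a completely arbitrary coloring that avoids the unit equilateral triangle contains every finite pattern of some zebra-like coloring. This strengthens the conjecture of Erdős, Graham, Montgomery, Rothschild, Spencer and Straus on nonequilateral triangles.

## 1 Introduction

Euclidean Ramsey theory asks which finite configurations must appear in one color when a Euclidean space is colored. We study three points and two colors in the plane, which we identify with $\mathbb C$.

A *coloring* is a map $\chi:\mathbb C\to\{1,-1\}$, where $1$ is black and $-1$ is white. A *triangle* is any set of three points, and a *copy* of a set is its image under an orientation-preserving rigid motion. A coloring *contains* a triangle if some copy is monochromatic, and *avoids* it otherwise. The *unit triangle* is the equilateral triangle of side $1$.

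Erdős et al. [3] observed that alternating half-open strips of width $\sqrt3/2$ avoid the unit triangle, and they made the following conjecture.

**Conjecture 1.1** ([3]). *Every coloring contains every nonequilateral triangle.*

Special triangles were treated in [2, 3, 7, 8], and Shkredov [9] handled further ones for measurable colorings. Rauch-Müller and Sagdeev [7] report that a full solution was announced in an online repository in October 2026, as a sketch with Lean code. We have not examined that solution, and we claim no priority for Conjecture 1.1.

A finer problem is to find all the colorings that do avoid a triangle. Erdős et al. conjectured that the strips are essentially the only example. Jelínek, Kynčl, Stolař and Valla [5] refuted this by constructing the *zebra-like* colorings, whose strips have wavy sides. They proved that there are no other examples among colorings with a locally finite polygonal boundary. They left the non-polygonal case open, even for regions bounded by continuous curves.

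We solve this problem for all Lebesgue measurable colorings. In Section 2 we show that a measurable coloring with almost no monochromatic unit triangles is, up to a null set, a coloring by two open sets. In Section 3 we prove our main result, Theorem 3.2: such a coloring is zebra-like. In Section 4 we drop measurability and show that a coloring avoiding the unit triangle contains all finite patterns of a zebra-like coloring. Only Section 4 uses the rigidity theorem of OpenAI [6].

Other triangles are reduced to equilateral ones by the following lemma.

**Lemma 1.2** ([3]; see [5, Lemma 1.3]). *A coloring that contains the equilateral triangle of side $a$ contains every triangle that has a side of length $a$.*

Throughout, $\mathbb T$ is the unit circle, $\sigma$ is its uniform probability measure, $\omega=e^{i\pi/3}$, and $\Lambda=\mathbb Z+\mathbb Z\omega$. We identify the motion $g(z)=x+uz$ with the pair $(x,u)\in\mathbb C\times\mathbb T$. The measure $dx\,d\sigma(u)$ is invariant under left and right multiplication.

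## 2 From measurable sets to open sets

Call a measurable function $f:\mathbb C\to[-1,1]$ *admissible* if, for almost all $(x,u)$,
$$f(x)f(x+u)+f(x+u)f(x+\omega u)+f(x+\omega u)f(x)=-1 .$$
Thus a measurable coloring is admissible exactly when almost no unit triangle is monochromatic. This section is devoted to the following statement.

**Proposition 2.1.** *Let $f$ be admissible. Let $B$ (respectively $W$) be the open set of points near which $f=1$ (respectively $f=-1$) almost everywhere, and let $\Delta=\mathbb C\setminus(B\cup W)$. Then:*

1. *$\Delta$ is a null set, and it is the boundary of both $B$ and $W$.*
2. *Neither $B$ nor $W$ contains a unit triangle.*
3. *For some $\rho>0$, every unit disc contains a disc of radius $\rho$ that misses $\Delta$.*

For $a,b,c\in[-1,1]$ we have
$$1+ab+bc+ca=\tfrac12(1+a)(1+b)(1+c)+\tfrac12(1-a)(1-b)(1-c)\ge0, \tag{1}$$
with equality exactly when $1$ and $-1$ both occur among $a,b,c$.

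Put $Af(x)=\int f(x+u)\,d\sigma(u)$. Let $f$ be admissible, and let $x$ lie outside a suitable null set. If $f(x)>-1$, then for almost all $u$ one of $f(x+u)$ and $f(x+\omega u)$ equals $-1$, so their sum is at most $0$. The symmetric statement holds if $f(x)<1$. Consequently:

- if $Af(x)\ne0$, then $f(x)=-\operatorname{sgn}Af(x)$;
- if $Af(x)=0$, then $f(x+\omega u)=-f(x+u)\in\{1,-1\}$ for almost all $u$.

The next proof uses density points, which were brought to plane coloring problems by Falconer [4].

**Lemma 2.2.** *If $f$ is admissible, then $Z=\{x:Af(x)=0\}$ is null. In particular, $f=\pm1$ almost everywhere.*

*Proof.* Otherwise let $x_0$ be a density point of $Z$. For a motion $g$ and $k=0,1,2$, put $G_k(g)=(-1)^kf(g(\omega^k))$. The set $Y$ where $G_0=G_1=G_2\in\{1,-1\}$ contains almost all of $Z\times\mathbb T$. Let
$$V_\varepsilon=\{(x,e^{i\theta}):|x|<\varepsilon,\ |\theta|<\varepsilon\},\qquad g_0=(x_0,u_0).$$
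For each fixed $C$, the measure of $g_0V_{C\varepsilon}\setminus Y$ is $o(\varepsilon^3)$, uniformly in $u_0$.

Let $R_k(t)$ be the rotation by $t$ about $\omega^k$, so that $G_k(gR_k(t))=G_k(g)$. The points $1,\omega,\omega^2$ are not collinear, so the generators of these rotations are linearly independent. By the inverse function theorem, every $h\in V_{2\varepsilon}$ equals $R_0(t_0)R_1(t_1)R_2(t_2)$ with $t_k=O(\varepsilon)$.

If the four motions $g$, $gR_0(t_0)$, $gR_0(t_0)R_1(t_1)$ and $gh$ lie in $Y$, then $G_0(g)=G_0(gh)$. So this equality holds for all $g\in g_0V_\varepsilon$ outside a set of measure $o(\varepsilon^3)$, uniformly in $h$ and $u_0$. Integrating over $h$, we find that $G_0$ agrees at two independent random points of $g_0V_\varepsilon$ with probability $1-o(1)$.

Fix a small $\varepsilon$. For every $u_0$, the function $G_0$ takes one value $c(u_0)\in\{1,-1\}$ on more than nine tenths of $g_0V_\varepsilon$. For nearby values of $u_0$ these boxes almost coincide, so $c$ is constant on $\mathbb T$. But $G_0(x,\omega u)=-G_0(x,u)$ on $Y$, which gives $c(\omega u_0)=-c(u_0)$, a contradiction. ∎

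**Lemma 2.3.** *Let admissible functions $f_n$ converge to $f$ in the weak-$*$ topology of $L^\infty$. Then $f$ is admissible, and almost every $x$ has a neighborhood on which $f_n=f(x)$ almost everywhere for all large $n$.*

*Proof.* For $k\in\mathbb Z$, the Fourier transform of the measure $u^k\,d\sigma(u)$ vanishes at infinity. Hence the convolutions of $f_n$ with this measure converge in $L^2_{\rm loc}$. Testing against functions $\psi(x)u^k$ shows that $f_n(x)f_n(x+u)\to f(x)f(x+u)$ weak-$*$ on $\mathbb C\times\mathbb T$. The other two products in the definition of admissibility are obtained by measure-preserving substitutions. Thus $f$ is admissible. By Lemma 2.2 all these functions take the values $\pm1$, so $f_n\to f$ in $L^1_{\rm loc}$.

Call $x$ *regular* for $f$ if $f=-\operatorname{sgn}Af\neq0$ at $x$ and at $\sigma$-almost every point of $x+\mathbb T$. Almost every point is regular. Suppose the conclusion fails at a regular point $x$. Along a subsequence, there are points $x_n\to x$, regular for $f_n$, with $f_n(x_n)\ne f(x)$. Since $\sigma*\sigma$ is absolutely continuous,
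$$\int|Af_n(x_n+u)-Af(x+u)|\,d\sigma(u)\le\iint|f_n(x_n+u+v)-f(x+u+v)|\,d\sigma(u)\,d\sigma(v)\to0 .$$
Taking signs, we get $f_n(x_n+u)\to f(x+u)$ in $\sigma$-measure. Hence $Af_n(x_n)\to Af(x)\ne0$. Taking signs again gives $f_n(x_n)=f(x)$ for large $n$, a contradiction. ∎

*Proof of Proposition 2.1.* Lemma 2.3, applied to a constant sequence, shows that $\Delta$ is null. A point of $\Delta$ outside $\overline W$ would therefore belong to $B$, and likewise with the colors exchanged. This proves part 1. Part 2 holds because $B$ and $W$ are open.

If part 3 fails, there are translates $f_n$ of $f$ that are not almost everywhere constant on any disc of radius $1/n$ inside the unit disc about $0$. A weak-$*$ convergent subsequence then contradicts Lemma 2.3. ∎

## 3 Measurable colorings

**Definition 3.1.** A coloring is *zebra-like* if, after a rigid motion, there is a continuous $1$-periodic function whose graph $L$ has the following properties, where $L_k=L+k\omega$ for $k\in\mathbb Z$.

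(a) The curves $L_k$ are disjoint, and the open region between $L_k$ and $L_{k+1}$ has color $(-1)^k$.

(b) For $p\in L_0$ and $q\in L_1$, we have $|p-q|\le1$ if and only if the line $pq$ makes an angle of at least $\pi/3$ with the real axis.

The colors of the points on the curves are unrestricted.

This is [5, Definition 3.2], with the curves taken to be graphs. By [5, Theorem 3.19], every zebra-like coloring can be recolored on its curves so that it avoids the unit triangle.

### 3.1 The result

**Theorem 3.2.** *For a Lebesgue measurable coloring $\chi$, the following are equivalent.*

(C1) *$\chi$ agrees almost everywhere with a zebra-like coloring.*

(C2) *$\chi$ agrees almost everywhere with a coloring that avoids the unit triangle.*

(C3) *Almost no unit triangle is monochromatic in $\chi$.*

*The curves in* (C1) *are graphs of $1/\sqrt3$-Lipschitz functions. Moreover, if $\chi$ itself avoids the unit triangle, then $\chi$ itself is zebra-like.*

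For polygonal colorings this is [5, Theorem 3.3]. The result just quoted gives (C1)⇒(C2), and Fubini's theorem gives (C2)⇒(C3).

The proof of (C3)⇒(C1) has three steps. First, only finitely many rotations of $\Lambda$ have a translate inside the boundary $\Delta$. Second, each arc of directions between these rotations carries a height function defined on the whole plane. Third, comparing the height functions of adjacent arcs shows that a single rotation of $\Lambda$ governs the coloring.

On one lattice, the heights are the classical ones for lozenge tilings and the triangular antiferromagnet [1, 10]. The new point is to glue them over all positions and over an arc of directions.

### 3.2 The proof

Fix an admissible $f$, with $B,W,\Delta$ as in Proposition 2.1. Redefine $f$ on a null set so that it equals $1$ on $B$ and $-1$ on $W$.

All functions on the plane considered below are locally constant off $\Delta$. Relations between their values are asserted whenever all the arguments lie off $\Delta$. Since $\Delta$ is closed and null, it suffices to check such a relation for almost every base point.

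Let $\Theta$ be the set of $u\in\mathbb T$ such that $x+u\Lambda\subseteq\Delta$ for some $x$. Note that $\omega\Theta=\Theta$.

**Lemma 3.3.** *The set $\Theta$ is finite.*

*Proof.* Otherwise there is a convergent sequence of distinct $u_j$, with $x_j+u_j\Lambda\subseteq\Delta$. Take a smooth $\psi\ge0$ supported in $|z|<\rho/2$, normalized so that the periodic functions
$$h_j(z)=\sum_{\lambda\in\Lambda}\psi(z-x_j-u_j\lambda)$$
have mean $1$. By Proposition 2.1, all the $h_j$ vanish on a common set of lower density $\delta>0$.

The frequencies of $h_j-1$ are the nonzero points $\xi$ of $u_j\Lambda^*$, where $\Lambda^*$ is the dual lattice. The coefficients are $O(|\xi|^{-2})$, uniformly in $j$. So the mean of $(h_j-1)^2$ is at most a constant $C$.

If $j\neq k$ and $\xi$ is a common frequency of $h_j-1$ and $h_k-1$, then $\bar u_j\xi$ and $\bar u_k\xi$ are distinct points of $\Lambda^*$. Thus $|\xi|\,|u_j-u_k|$ is bounded below. Hence the mean of $(h_j-1)(h_k-1)$ tends to $0$ as $j,k\to\infty$ with $j\ne k$.

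The average of $n$ functions $h_j-1$ with large indices therefore has mean square at most $2C/n$. It equals $-1$ on a set of lower density $\delta$, which is impossible for $n>2C/\delta$. ∎

Add the sixth roots of unity to $\Theta$, so that it is nonempty. From now on, an *arc* is a component of $\mathbb T\setminus\Theta$.

**Lemma 3.4.** *For each arc $I$ there are a constant $c_I$ and a locally constant function $H_I:\mathbb C\setminus\Delta\to\mathbb R$ such that $H_{\omega I}=-H_I$ and*
$$H_I(x+u)-H_I(x)=c_I-f(x)f(x+u)\qquad(u\in\overline I). \tag{2}$$

*Proof.* Let $M=\mathbb C\times I$. For $\lambda\in\Lambda$, put $U_\lambda=\{g\in M:g(\lambda)\notin\Delta\}$. These sets are open and have full measure. They cover $M$ by the definition of $\Theta$. Call $g$ *generic* if it lies in all of them.

Direct the edges of the triangular lattice $\Lambda$ along $1,\omega^2,\omega^4$, so that each face is a directed cycle. For generic $g$, give the edge $\lambda\lambda'$ the weight $-\frac13-f(g(\lambda))f(g(\lambda'))$. No face is monochromatic, so the weights around each face sum to zero. Hence the signed sum $\psi_{\lambda\mu}(g)$ of the weights along a path from $\lambda$ to $\mu$ does not depend on the path.

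*Step 1: if $\lambda\lambda'$ is an edge and $V\subseteq M$ is open and connected, then $V\cap(U_\lambda\cup U_{\lambda'})$ is connected.*

Let $\varphi$ be a locally constant $\{0,1\}$-valued function on this set. Let $X_\lambda$ be the vector field that generates right multiplication by rotations about $\lambda$. Its flow fixes the point $g(\lambda)$, so almost all its orbits lie in $U_\lambda$. Thus $X_\lambda\varphi=0$ on $V$ in the sense of distributions, and likewise $X_{\lambda'}\varphi=0$.

The difference $X_\lambda-X_{\lambda'}$ generates translations perpendicular to the edge, and the commutator $[X_\lambda,X_{\lambda'}]$ generates translations along it. So the two fields and their commutator span every tangent space. Therefore $\varphi$ is constant almost everywhere on $V$, and hence constant on its domain.

*Step 2: $\psi_{\lambda\mu}$ extends to a locally constant function on $U_\lambda\cap U_\mu$.*

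Let $V\subseteq U_\lambda\cap U_\mu$ be open and connected, and fix a path $P$ from $\lambda$ to $\mu$. Intersect $V$ with $U_\nu\cup U_{\nu'}$ for each of the finitely many edges $\nu\nu'$ that meet $P$. By Step 1, the resulting open set $V'$ is connected. It contains all generic points of $V$.

Let $g\in V'$. If $g$ maps a vertex of $P$ into $\Delta$, then it maps all six neighbors of that vertex off $\Delta$. We can therefore reroute $P$ around each such vertex, obtaining a path that $g$ maps entirely off $\Delta$. It follows that $\psi_{\lambda\mu}$ is constant on the generic points near $g$. Since $V'$ is connected, $\psi_{\lambda\mu}$ is constant on the generic points of $V$.

*Step 3: gluing.*

By density, $\psi_{\lambda\mu}+\psi_{\mu\nu}=\psi_{\lambda\nu}$ on $U_\lambda\cap U_\mu\cap U_\nu$. As $M$ is simply connected, this Čech cocycle is a coboundary. That is, there are locally constant functions $h_\lambda$ on $U_\lambda$ with $h_\mu-h_\lambda=\psi_{\lambda\mu}$. They are unique up to one common additive constant.

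Since $U_0=(\mathbb C\setminus\Delta)\times I$ and $I$ is connected, $h_0(x,u)=H(x)$ for a locally constant function $H$. For $\nu\in\Lambda$, the functions $(x,u)\mapsto h_{\lambda-\nu}(x+u\nu,u)$ solve the same system. By uniqueness, $h_\nu(x,u)-H(x+u\nu)$ is constant.

Taking $\nu=1,\omega^2,\omega^4$ shows that $H$ satisfies (2) for the arcs $I,\omega^2I,\omega^4I$. Exchanging the roles of $x$ and $x+u$ shows that $-H$ satisfies (2) for the three opposite arcs. Finally, (2) extends to the endpoints of the arcs by local constancy. ∎

For $u\in\Theta$, let $u^-$ and $u^+$ be the arcs just before and just after $u$ in counterclockwise order. Put
$$K_u=\tfrac12(H_{u^+}-H_{u^-}),$$
so that $K_{\omega u}=-K_u$. Subtracting the two instances of (2) at $u$ shows that $K_u(x+u)-K_u(x)$ is constant. The same holds with $\omega^ku$ as the shift. Hence there is a real-linear function $\ell_u$ with
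$$K_u(x+\lambda)=K_u(x)+\ell_u(\lambda)\qquad(\lambda\in u\Lambda). \tag{3}$$

Let $\Delta_u$ be the set of points in no neighborhood of which $K_u$ is constant. It is a closed, $u\Lambda$-invariant subset of $\Delta$. It is empty only if $K_u$ is constant.

Some $\Delta_u$ is nonempty. Otherwise all the $H_I$ would differ by constants, so $H_{\omega I}=-H_I$ would make them constant. By (2), the product $f(x)f(x+u)$ would then be the same sign for all $x$ and $u$, contrary to admissibility.

Call a point $x$ *tame* if $x+I\not\subseteq\Delta$ for every arc $I$. This is an open condition. Let $x\in\Delta$ be tame, and choose $v\in I$ with $x+v\notin\Delta$. By (2),
$$H_I=\text{const}+\gamma_x(I)f\quad\text{near }x,\qquad\text{where }\gamma_x(I)=f(x+v). \tag{4}$$
Both colors occur near $x$, so $\gamma_x(I)$ does not depend on the choice of $v$. It also follows that $\gamma_x(\omega I)=-\gamma_x(I)$, and that $\gamma_{x'}=\gamma_x$ for all $x'\in\Delta$ near $x$.

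Put $j_x(u)=\frac12(\gamma_x(u^+)-\gamma_x(u^-))$. Then
$$K_u=\text{const}+j_x(u)f\quad\text{near }x. \tag{5}$$
We call $u$ a *jump* of $x$ if $j_x(u)\ne0$, or equivalently if $x\in\Delta_u$. Jumps exist, consecutive jumps have opposite signs, and $j_x(\omega u)=-j_x(u)$.

Let $\Gamma$ be the countable additive group generated by $\Theta$. Call $x$ *good* if every point of $x+\Gamma$ is tame.

**Lemma 3.5.** *Every nonempty $\Delta_u$ contains a good point.*

*Proof.* Otherwise, by Baire's theorem, there are $z\in\Gamma$, an arc $I$, and an open disc $V$ centered at some $p\in\Delta_u$, such that
$$(\Delta_u\cap V)+z+I\subseteq\Delta .$$
So if $y\notin\Delta$, the curve $y-z-I$ misses $\Delta_u\cap V$.

Fix distinct $v,v'\in I$. They are not parallel, so every small $h$ can be written as $a+b$, where $a=v-ve^{is}$ and $b=v'-v'e^{it}$ with $s,t$ small. For almost every $x$ near $p$, the points $x+z+v$ and $x+a+z+v'$ lie off $\Delta$. The two corresponding curves join $x$ to $x+a$ and $x+a$ to $x+h$ inside $V\setminus\Delta_u$. Hence $K_u(x+h)=K_u(x)$.

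Thus $K_u$ is constant near $p$, a contradiction. ∎

The next lemma replaces the hexagon of boundary points found in [5, Claim 3.11]. We write
$$\mathcal C=\{re^{i\phi}:r>0,\ \pi/6<\phi<5\pi/6\}.$$

**Lemma 3.6.** *Every good point $x\in\Delta$ has a jump $u$, called its direction, with the following properties.*

1. *The jumps of $x$ are exactly the six points $\omega^ku$, and $j_x(u)=1$.*
2. *For $y$ near $x$, we have $f(y\pm u)=f(y)$, and $f(y+\omega^ku)=-f(y)$ for $k=1,2,4,5$.*
3. *If $v\in\mathbb T$ and $0<|\operatorname{Im}v|<\sqrt3/2$, then $x+uv\notin\Delta$ and $f(x+uv)=\operatorname{sgn}\operatorname{Im}v$.*
4. *$\ell_u(u)=0$ and $\ell_u(\omega u)=2$.*

*Proof.* Write $j=j_x$, and let $u$ be any jump of $x$. The point $x+u$ is tame and lies in $\Delta_u$. Applying (5) at $x$ and at $x+u$, and using (3), we get a sign $t(u)$ such that
$$f(y+u)=t(u)f(y)\qquad\text{for }y\text{ near }x. \tag{6}$$

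Let $I=u^\pm$, let $v\in I$ be close to $u$, and put $y'=y+u-v$. Apply (2) to the pairs $(y,y+u)$ and $(y',y+u)$, and subtract. By (4) and (6),
$$\pm j(u)\bigl(f(y')-f(y)\bigr)=H_I(y')-H_I(y)=t(u)\bigl(f(y)f(y')-1\bigr).$$
Put $s(u)=t(u)j(u)$. Since $f(y)f(y')\le1$, we conclude that near $x$ the function $s(u)f$ does not decrease under either of the translations
$$u(e^{i\theta}-1),\qquad u(1-e^{-i\theta})\qquad(\theta>0\text{ small}). \tag{7}$$
Letting $\theta\to0$, we see that the directional derivative $s(u)\,\partial_{iu}f$ is a nonnegative distribution near $x$.

This distribution does not vanish on any disc about $x$. If it did, $f$ would depend there only on the coordinate along $u$. The two translations in (7) change this coordinate by opposite nonzero amounts. So $f$ would be both nondecreasing and nonincreasing in it, and hence constant near $x$.

Choose a smooth $\psi\ge0$ with small support and $\psi(x)>0$, and put $\mathbf n=-\int f\,\nabla\psi$. For every jump $u$, the scalar product of $iu$ and $\mathbf n$ is nonzero and has sign $s(u)$. Rotate the plane so that $\mathbf n$ is a posit multiple of $i$. Then
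$$t(u)j(u)=\operatorname{sgn}\operatorname{Re}u\ne0\qquad\text{for every jump }u.$$
In particular, no jump has argument congruent to $\pi/6$ modulo $\pi/3$.

Take a jump $u$ with $|\arg u|<\pi/6$. Since $j(\omega^ku)=(-1)^kj(u)$, the last formula gives
$$t(\pm u)=j(u),\qquad t(\omega^ku)=-j(u)\quad(k=1,2,4,5).$$
If $j(u)=-1$, the unit triangle $\{y,\,y+\omega u,\,y+\omega^2u\}$ is monochromatic by (6). So every jump with $|\arg u|<\pi/6$ is positive. As consecutive jumps have opposite signs, there is only one such jump. This proves parts 1 and 2.

Now rotate so that $u=1$. Since $s(\omega)=s(\bar\omega)=1$, the function $f$ is nondecreasing near $x$ in both extreme directions of $\mathcal C$. Both colors accumulate at $x$. Therefore, near $x$, the cone $x+\mathcal C$ lies in $B$ and the cone $x-\mathcal C$ lies in $W$.

Let $v$ be as in part 3. One of $\pm iv$ lies in $\mathcal C$, so the unit circle about $x+v$ meets both $B$ and $W$ arbitrarily close to $x$. If $y\notin\Delta$ is close enough to $x+v$, the unit circle about $y$ therefore meets $\Delta$ at a point $x'$ near $x$. Here $y-x'$ is close to $v$, and $\gamma_{x'}=\gamma_x$.

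By part 1, $\gamma_x$ equals $\operatorname{sgn}\operatorname{Im}v$ on all arcs near $v$. So $f(y)=\operatorname{sgn}\operatorname{Im}v$ by (4). (If $y-x'\in\Theta$, first move $y$ slightly along $x'+\mathbb T$.) Thus $f$ is constant near $x+v$, which proves part 3.

For part 4, write $K_1=\kappa+f$ near $x$. By (3) and part 2, $K_1$ equals $\kappa+1+\ell_1(1)$ at the black points near $x+1$. It equals $\kappa-1+\ell_1(\omega)$ at the black points near $x+\omega$. By part 3, a black curve joins these two neighborhoods, so $\ell_1(\omega)-\ell_1(1)=2$. In the same way, the black curve from $x-1$ to $x+\omega^2$ gives $\ell_1(\omega^2)+\ell_1(1)=2$. Since $\omega^2+1=\omega$, part 4 follows. ∎

Fix a good point $x\in\Delta$, and rotate the plane so that its direction is $1$.

**Lemma 3.7.** *If $u\in\Theta$ and $u^6\ne1$, then $K_u$ is constant.*

*Proof.* For $\lambda\in\Lambda$, the point $x+\lambda$ is good and lies in $\Delta_1$. By part 1 of Lemma 3.6, its jumps are the sixth roots of unity, so $K_u$ is constant near it. By part 4, its direction is $\pm1$.

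By part 3, a curve missing $\Delta$ except at its ends joins $x+\lambda+1$ to $x+\lambda+\omega$. Another such curve joins $x+\lambda-1$ to $x+\lambda+\omega^2$. The two displacements are $\omega^2$ and $\omega$, which generate $\Lambda$. Hence $K_u$ has one and the same value near all points of $x+\Lambda$.

By the pigeonhole principle, there are $\mu\in u\Lambda\setminus\{0\}$ and $\lambda\in\Lambda$ with $|\mu-\lambda|$ arbitrarily small. Then (3) gives $\ell_u(\mu)=0$. The pair $\omega\mu,\omega\lambda$ similarly gives $\ell_u(\omega\mu)=0$. Thus $\ell_u=0$.

By part 4 of Lemma 3.6, $\Delta_u$ contains no good point. By Lemma 3.5, it is empty. ∎

*Proof of Theorem 3.2.* By Lemma 3.7, the functions $H_I$ for the arcs between $1$ and $\omega$ agree up to constants. Since $H_{1^-}=-H_{\omega^-}$, they also agree with $K_1$ up to constants. Put $N=K_1/2$. By Lemma 3.6,
$$N(y+1)=N(y),\qquad N(y+\omega)=N(y+\omega^2)=N(y)+1. \tag{8}$$

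The constants $c_I$ of these arcs coincide, because (2) holds at their common endpoints. Evaluating (2) near $x$ with the shift $1$ shows that they equal $1$. Hence
$$N(y+v)-N(y)=\tfrac12\bigl(1-f(y)f(y+v)\bigr)\qquad(0\le\arg v\le\pi/3). \tag{9}$$
For the arcs between $\omega$ and $\omega^2$, the height function is $-2N$ up to a constant. Evaluating at $v=\omega$ gives
$$N(y+v)-N(y)=\tfrac12\bigl(3+f(y)f(y+v)\bigr)\ge1\qquad(\pi/3\le\arg v\le2\pi/3). \tag{10}$$

The unit vectors $v$ in (9) generate $\mathbb C$ as a group, and they preserve $e^{i\pi N}f$. After adding a constant, we may thus assume that $N$ is integer-valued and $f=(-1)^N$.

By (8) and (10), $N$ does not decrease under the translations $v-\omega$ and $v-\omega^2$, for $v$ as in (10). Sums of such vectors approximate every point of $\overline{\mathcal C}$. So $N(y+z)\ge N(y)$ for all $z\in\overline{\mathcal C}$. It follows that, off $\Delta$, the set $\{N\ge0\}$ is the region above the graph $L$ of a $1/\sqrt3$-Lipschitz function.

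By (8), this function is $1$-periodic, and $\{N\ge k\}$ is the region above $L_k=L+k\omega$. The function oscillates by at most $1/(2\sqrt3)$, so the curves $L_k$ are disjoint. Thus $\Delta=\bigcup_kL_k$, and Definition 3.1(a) holds.

To check (b), let $p\in L_0$, $q\in L_1$ and $z=q-p$. Both $q-\omega$ and $q-\omega^2$ lie on $L_0$. So $z$ lies in the two horizontal double cones of half-angle $\pi/6$ with apexes $\omega$ and $\omega^2$.

The outer halves of these cones meet the closed unit disc only at their apexes. Hence, if $|z|\le1$, then $z$ lies in the rhombus with vertices $\omega,\ 2i/\sqrt3,\ \omega^2,\ i/\sqrt3$. In particular, $\pi/3\le\arg z\le2\pi/3$.

Conversely, suppose that the angle is at least $\pi/3$ but $|z|>1$. As $\operatorname{Im}z>0$, the vector $v=z/|z|$ is covered by (10). The point $p+v$ lies strictly below $L_1$. For $y$ slightly above $p$ we then have $N(y)=0$ and $N(y+v)\le0$, contradicting (10). This proves (C3)⇒(C1).

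Finally, suppose that $\chi$ avoids the unit triangle and equals $f$ almost everywhere. Let $y\notin\Delta$. For $v\in\mathbb T$ near $1$, the points $y+\omega v$ and $y+\omega^2v$ lie off $\Delta$, and $f$ equals $-f(y)$ at both. So $\chi(y)=f(y)$, provided that $\chi=f$ at almost every point of $(y+\mathbb T)\setminus\Delta$.

Since $\sigma*\sigma$ is absolutely continuous, this proviso holds at almost every point of any given unit circle. Hence $\chi=f$ almost everywhere on each unit circle, off $\Delta$. The proviso therefore holds at every $y$. Thus $\chi=f$ off $\Delta$, and $\chi$ is zebra-like. ∎

### 3.3 Nonequilateral triangles

**Corollary 3.8.** *For every positive $a\ne1$, a zebra-like coloring $\zeta$ contains an equilateral triangle of side $a$ with no vertex on its curves. Consequently, if a measurable coloring avoids a triangle $T$, then $T$ is equilateral and the coloring is a correspondingly scaled zebra-like coloring.*

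*Proof.* If the first claim fails, the coloring $z\mapsto\zeta(az)$ satisfies (C3), so it is almost everywhere zebra-like. But the mean spacing of its curves is $\sqrt3/(2a)$ rather than $\sqrt3/2$.

A coloring that avoids $T$ also avoids the equilateral triangle on each side of $T$, by Lemma 1.2. The second claim now follows from the first and Theorem 3.2. ∎

## 4 Arbitrary colorings

We now make no regularity assumption.

**Theorem 4.1.** *Let $\chi$ be any coloring that avoids the unit triangle. There is a zebra-like coloring $\zeta$ with the following property. For every finite set $X$ that misses the curves of $\zeta$, some motion $g$ satisfies $\chi(g(x))=\zeta(x)$ for all $x\in X$.*

Let $E$ be the additive group of algebraic numbers with the discrete topology, and let $\widehat E$ be its compact dual. Let $C\subseteq\widehat E$ consist of the restrictions of the continuous characters of $\mathbb C$. The rotations in $E\cap\mathbb T$ act on $\widehat E$. We use the following result from a recent manuscript.

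**Theorem 4.2** ([6, Section 2]). *Let $\nu$ be a Borel probability measure on $\widehat E$ that is invariant under $E\cap\mathbb T$. If $\nu(C)=0$, then $\nu$ is Haar measure.*

The construction of $F$ below is the transfer method of [6], adapted to triangles. Lemma 2.2 will show that in our setting the transfer loses no information.

*Proof of Theorem 4.1.* The group of motions is solvable, and hence amenable as a discrete group. So the orbit closure of $\chi$ in $\{1,-1\}^{\mathbb C}$ carries an invariant Radon probability measure $\mathbb P$. Let $\xi_z$ be the random color of the point $z$. Since no unit triangle is monochromatic, invariance gives $\mathbb E\,\xi_0\xi_u=-1/3$ for $u\in\mathbb T$.

The translations $T_z$, $z\in E$, act unitarily on $L^2(\mathbb P)$. Let $\mathcal H$ be the closed subspace of those $\varphi$ for which $T_z\varphi\to\varphi$ as $|z|\to0$. By Bochner's theorem, $\mathcal H$ consists of the vectors whose spectral measure is concentrated on $C$.

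Write $\xi_0=F+w$, with $F\in\mathcal H$ and $w\perp\mathcal H$. Truncating $F$ to $[-1,1]$ keeps it in $\mathcal H$ and does not increase its distance from $\xi_0$. So $|F|\le1$.

The spectral measure of $w$ is rotation-invariant and vanishes on $C$. By Theorem 4.2, $\langle T_uw,w\rangle=0$ for $u\in E\cap\mathbb T$. Hence $\langle T_uF,F\rangle=-1/3$.

The map $z\mapsto T_zF$ extends continuously to $\mathbb C$. It therefore has a jointly measurable version $(F_z)_{z\in\mathbb C}$ with values in $[-1,1]$. By continuity, $\mathbb E\,F_xF_{x+u}=-1/3$ for all $x\in\mathbb C$ and $u\in\mathbb T$. By (1) and Fubini's theorem, the function $z\mapsto F_z$ is almost surely admissible. Lemma 2.2 now gives $\|F\|_2=1$, so $w=0$.

In particular, $\|\xi_r-\xi_0\|_2\to0$ as $r\to0$ through positive rationals. Every $h$ with $|h|\le2r$ is a sum of two vectors of length $r$, so by invariance
$$\|\xi_{z+h}-\xi_z\|_2\le2\|\xi_r-\xi_0\|_2 .$$
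Thus $z\mapsto\xi_z$ is continuous on all of $\mathbb C$. For each $z$, we conclude that $F_z=\xi_z$ almost surely.

By Theorem 3.2, the random function $z\mapsto F_z$ is almost surely zebra-like, as an element of the separable space $L^1_{\rm loc}$. Choose a zebra-like $\zeta$ in the support of its distribution.

Let $X$ be a finite set missing the curves of $\zeta$, so that $\zeta$ is constant near each point of $X$. With positive probability, the set of $t$ such that $F_{x+t}=\zeta(x)$ for all $x\in X$ has positive measure. By Fubini's theorem, there is a fixed $t$ for which
$$\mathbb P\bigl(\xi_{x+t}=\zeta(x)\text{ for all }x\in X\bigr)>0 .$$
This event is open and meets the orbit closure of $\chi$, so it meets the orbit itself. ∎

**Corollary 4.3.** *A coloring that avoids the unit triangle contains every triangle that is not congruent to it. Furthermore, each of its two color classes contains a copy of every finite set of width less than $\sqrt3-1$.*

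*Proof.* The first statement follows from Theorem 4.1, Corollary 3.8 and Lemma 1.2.

For the second, let $p$ be a lowest point of the curve $L_0$ of $\zeta$. Let $q$ be a highest point of $L_1$ with $|\operatorname{Re}(q-p)|\le1/2$. By Definition 3.1(b), $|p-q|\le1$, so $L$ oscillates by at most $1-\sqrt3/2$. Each region of $\zeta$ therefore contains a straight open strip of width $\sqrt3-1$, and Theorem 4.1 applies. ∎

Together with Lemma 1.2 and scaling, the first statement gives Conjecture 1.1.

## 5 Concluding remarks

Theorem 3.2 and Corollary 3.8 describe every measurable coloring that avoids a triangle, apart from the colors on its curves. For non-measurable colorings our conclusion is weaker. Theorem 4.1 finds all the finite patterns of a zebra-like coloring, but it does not show that the coloring itself is zebra-like.

By Theorem 3.2, the remaining question is exactly whether every coloring that avoids the unit triangle is Lebesgue measurable. We have not been able to decide this.
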